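\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[The light ray transform and convexity]{The light ray transform on stationary spacetimes with a convex function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth stationary Lorentzian manifolds of dimension $1+n$, $n\ge2$, and regions carrying a function that is strictly convex along magnetic geodesics. We prove that the light ray transform is injective there, modulo its natural kernel, on tensors of any rank with polynomial growth in time. No finite degree property is assumed. For $n=2$ the proof uses $L^2$ estimates on transport twistor space. It also shows that the geodesic X-ray transform is s-injective on every smooth non-trapping surface with strictly convex boundary.
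\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold with boundary, of dimension $n\ge2$, and let $\omega$ be a real 1-form on $M$. All objects are $C^\infty$. We equip $\overline M=\R\times M$ with the stationary Lorentzian metric
\[
\overline g=-(dt+\omega)^2+g .
\]
Its null geodesics project to magnetic geodesics on $M$, and we parametrize them so that they point to the future and the projections have unit speed. Write $G$ for the generator of the magnetic flow on the unit sphere bundle $SM$. The light ray transform of a symmetric $m$-tensor $\alpha$ on $\overline M$ is
\[
(\mathcal L_m\alpha)(\gamma)=\int\alpha_{\gamma(s)}(\dot\gamma(s),\dots,\dot\gamma(s))\,ds ,
\]
where $\gamma$ is a null geodesic with endpoints on $\p\overline M$. It annihilates the tensors
\begin{equation}\label{kernel}
\overline d^s\beta+\xi\,\overline g,\qquad \beta|_{\p\overline M}=0 .
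\end{equation}
Here $\overline d^s$ is the symmetrized covariant derivative, $\beta$ and $\xi$ are symmetric of ranks $m-1$ and $m-2$, and tensors of negative rank are zero.

A function on $SM$ has \emph{degree $m$} if on each fibre it is the restriction of a polynomial of degree at most $m$. Degree $-1$ means that it vanishes. Oksanen, Paternain and Sarkkinen \cite[Thm.~1.1]{OPS} proved that the kernel of $\mathcal L_m$ is given by \eqref{kernel} under two hypotheses. First, $\alpha$ has compact support. Second, $G$ is non-trapping and has the \emph{finite degree property}: if $u\in C^\infty(SM)$ vanishes on $\p SM$ and $Gu$ has finite degree, then so does $u$. The second hypothesis amounts to assuming that the magnetic tensor tomography problem has been solved.

Our aim is to replace the finite degree property by a geometric condition, to drop compact support, and to use only local data. Call a function or tensor \emph{tempered} if each of its derivatives grows at most polynomially in $t$, locally uniformly in the other variables. Let $y$ be the distance to $\p M$. The boundary is \emph{strictly magnetic convex} at $x$ if $G^2y<0$ at the unit vectors of $T_x\p M$.

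\begin{theorem}\label{main}
Let $n\ge2$, $m\ge0$, $\rho\in C^\infty(M)$ and $U=\{\rho>0\}$. Assume that $G^2\rho>0$ on $SU$ and that $\p M$ is strictly magnetic convex at the points of $U\cap\p M$. Let $\alpha$ be a tempered symmetric $m$-tensor on $\R\times U$ such that $(\mathcal L_m\alpha)(\gamma)=0$ for all null geodesics $\gamma$ in $\R\times U$ with endpoints on $\p\overline M$. Then $\alpha$ has the form \eqref{kernel} on $\R\times U$, with $\beta$ and $\xi$ tempered.
\end{theorem}

Conjugate points are allowed, and nothing is assumed outside $U$, where there may be trapped rays. If $G^2\rho>0$ on all of $SM$, we can add a constant to $\rho$ and take $U=M$. For a static metric in dimension $1+2$ such a function comes for free.

\begin{corollary}\label{static}
Let $(M,g)$ be a non-trapping oriented surface with strictly convex boundary, and let $\omega=0$. For every $m$, each tempered tensor in the kernel of $\mathcal L_m$ has the form \eqref{kernel}.
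\end{corollary}

The closest earlier results are as follows. Feizmohammadi, Ilmavirta and Oksanen \cite{FIO} treated compactly supported functions under a convex foliation condition when $n\ge3$, and reduced the static tensor problem to tensor tomography on $M$. For $n\ge3$, Zhou \cite{Zho} inverted the magnetic X-ray transform up to rank two under such a condition, and geodesic flows were treated in \cite{UV,SUV,dHUZ}. The extension to all ranks for magnetic flows with $n\ge3$, and the removal of compact support, were anticipated without proof in \cite{OPS}. For $n=2$, the finite degree property was known for simple magnetic systems \cite{Ain}. See also \cite{Ste} for analytic metrics and \cite{BMO} for stability questions. Theorem~\ref{main} says nothing about systems that have the finite degree property but no convex function. We note that for $n\ge3$ a simple manifold need not have a convex foliation \cite{Ama}.

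\subsection{Applications to X-ray transforms}

Tempered fields include time-independent and time-harmonic ones. We therefore obtain the finite degree property as a conclusion, together with its attenuated version.

\begin{corollary}\label{fdp}
Let $n\ge2$. Suppose that $\p M$ is strictly magnetic convex and that $G^2\rho>0$ on $SM$ for some $\rho\in C^\infty(M)$. Let $\tau\in\R$. If $u\in C^\infty(SM)$ vanishes on $\p SM$ and $(G+i\tau(1-\omega))u$ has degree $m$, then $u$ has degree $m-1$.
\end{corollary}

In two dimensions the result appears to be new already for the geodesic X-ray transform of functions.

\begin{corollary}\label{xray}
Let $(M,g)$ be an oriented surface. For an open set $U\subset M$ consider the following property: every symmetric tensor $p$ that integrates to zero over the geodesics in $U$ with endpoints on $\p M$ satisfies $p=d^sq$ in $U$, for some $q$ vanishing on $U\cap\p M$.
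\begin{enumerate}
\item[(a)] Every point at which $\p M$ is strictly convex has arbitrarily small neighbourhoods with this property.
\item[(b)] If $M$ is non-trapping and $\p M$ is strictly convex, then $U=M$ has this property.
\end{enumerate}
\end{corollary}

Part (a) is the two-dimensional counterpart of the uniqueness theorem of Uhlmann and Vasy \cite{UV}, whose method requires $n\ge3$. Part (b) was known for simple surfaces \cite{PSU13} and, for functions, for real-analytic metrics \cite{MST}. To our knowledge both statements were open for general smooth metrics; see \cite{PSU23,JR} for background. The transform is unstable in the presence of conjugate points \cite{MSU}, and uniqueness in the plane fails for general smooth weights \cite{Bom}. A proof must therefore use more than ellipticity.

\subsection{Method}

Everything follows from a unique continuation result for the transport equation, Proposition~\ref{ucp}. For $n=2$ we prove it on the transport twistor space of Bohr and Paternain \cite{BP}; see also \cite{BMP}, and \cite{Mon} for magnetic flows. The main new step is the construction of a plurisubharmonic function that separates the fibres near a convex point from the fibres where a cutoff produces errors. H\"ormander's method \cite{Hor} then gives a Runge approximation for the adjoint equation. The construction was suggested by the edge-of-the-wedge theorem and by the propagation of holomorphic extendability along discs \cite{HT}. It uses a small exponent as in \cite{DF}.

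For $n\ge3$ we use the exponential weight and almost tangent rays of \cite{UV}, with the semiclassical scaling of \cite{Vas}. In place of the solenoidal gauge of \cite{SUV} we impose a fibrewise condition on the solution of the transport equation. This gauge preserves supports and handles all ranks at once.

Section 2 passes from tensors to the transport equation, and Section 3 deduces the results above from unique continuation. Sections 4 and 5 prove unique continuation for $n=2$ and $n\ge3$. The appendices contain a Levi form computation and a regularity lemma.

\section{From light rays to the transport equation}

Let $\varphi_s$ be the magnetic flow. We identify $(t,x,v)\in\R\times SM$ with the null vector $\overline v=(1-\omega_x(v))\p_t+v$. By \cite[Secs.~2, 3]{OPS}, the geodesic flow of $\overline g$ restricts to a flow $\phi_s$ on $\R\times SM$ with generator
\[
X=(1-\omega)\p_t+G .
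\]
For a symmetric tensor $\alpha$ put $T\alpha(t,x,v)=\alpha_{(t,x)}(\overline v,\dots,\overline v)$. Differentiation along a null geodesic gives
\begin{equation}\label{XT}
XT\beta=T\,\overline d^s\beta .
\end{equation}

\begin{lemma}\label{alg}
At each point, $T$ maps the symmetric $m$-tensors onto the functions of degree $m$, and its kernel consists of the tensors $\xi\,\overline g$.
\end{lemma}

\begin{proof}
Regard $\alpha$ as a homogeneous polynomial in $v$ and $v^0=dt+\omega$. Division by $\overline g=|v|^2-(v^0)^2$ gives a unique decomposition $\alpha=\xi\,\overline g+p_m(v)+v^0p_{m-1}(v)$, with $p_j$ homogeneous of degree $j$. Then $T\alpha=p_m+p_{m-1}$. Separating even and odd parts shows that each function of degree $m$ on the sphere has exactly one such representation.
\end{proof}

In particular $X$ and $G$ raise the degree by at most one. We also need to divide by linear functions.

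\begin{lemma}\label{div}
Let $d\ge1$. If a function of degree $m$ on $S^d$ vanishes on $\{v_1=0\}$, it equals $v_1$ times a function of degree $m-1$.
\end{lemma}

\begin{proof}
Write it as $p(v')+v_1q(v)$, where $v=(v_1,v')$. The polynomial $p$ vanishes for $|v'|=1$, so it is divisible by $1-|v'|^2$, which equals $v_1^2$ on $S^d$.
\end{proof}

The next lemma is proved in Appendix~\ref{appB}.

\begin{lemma}\label{reg}
Let $U$ be as in Theorem~\ref{main}. Suppose that $f$ is tempered on $\R\times SU$ and integrates to zero over all orbits of $X$ in $\R\times SU$ with endpoints over $\p M$. Then $f=Xu$ for a tempered $u\in C^\infty(\R\times SU)$ that vanishes over $U\cap\p M$. If $f$ is independent of $t$, so is $u$.
\end{lemma}

The following proposition is the core of the paper. Its proof occupies Sections~\ref{sec2} and~\ref{sec3}.

\begin{proposition}\label{ucp}
Let $N$ be a manifold without boundary of dimension $n\ge2$, equipped with $g$ and $\omega$. Let $\rho\in C^\infty(N)$ satisfy $\rho(x_0)=0$, $d\rho(x_0)\ne0$ and $G^2\rho>0$ on $S_{x_0}N$. Suppose that $u\in C^\infty(\R\times SN)$ is tempered, that $u=0$ over $\{\rho>0\}$, and that $f=Xu$ has degree $m$. Then $u$ has degree $m-1$ on $\R\times SN_0$ for some neighbourhood $N_0$ of $x_0$.
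\end{proposition}

\section{Main theorem}

We first prove the transport version of Theorem~\ref{main}.

\begin{theorem}\label{transport}
Let $U$ be as in Theorem~\ref{main}. If $u\in C^\infty(\R\times SU)$ is tempered and vanishes over $U\cap\p M$, and $Xu$ has degree $m$, then $u$ has degree $m-1$.
\end{theorem}

\begin{proof}
Subtracting from $u$ its spherical harmonics of order less than $m$ preserves the hypotheses. So we assume that $u$ is fibrewise orthogonal to the functions of degree $m-1$, and we show that $u=0$.

First, $u$ vanishes to infinite order at $\p M$. Suppose that $u=y^kw$ near $U\cap\p M$, with $w$ smooth and $k\ge1$. Then
\[
y^{1-k}Xu=k\,dy(v)\,w+yXw
\]
has degree $m$, and hence so does $dy(v)\,w|_{y=0}$. By Lemma~\ref{div}, $w|_{y=0}$ has degree $m-1$. By orthogonality it is zero, so $u$ is divisible by $y^{k+1}$.

Extend $g,\omega,\rho$ across $\p M$, and let $N$ be an open set in the extension with $N\cap M=U$. The extension of $u$ by zero is smooth and tempered on $\R\times SN$. Let $K\subset U$ be the closure in $N$ of the open set of those $x$ for which $u(\cdot,x,\cdot)\not\equiv0$.

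Suppose that $K\neq\emptyset$. The sets $M\cap\{\rho\ge c\}$, $c>0$, are compact, so $\rho|_K$ has a maximum at some $x_0$. If $d\rho(x_0)=0$, then $G^2\rho>0$ makes $x_0$ a strict local minimum of $\rho$. Then $x_0$ is isolated in $K$, which is impossible. Thus Proposition~\ref{ucp} applies to $\rho-\rho(x_0)$. Together with orthogonality it gives $u=0$ over a neighbourhood of $x_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{reg} and Theorem~\ref{transport}, $T\alpha=Xu$, where $u$ is tempered, has degree $m-1$ and vanishes over $U\cap\p M$. The decomposition in Lemma~\ref{alg} is given by smooth bundle maps independent of $t$. Hence $u=T\beta$ with $\beta$ tempered and zero on the boundary. By \eqref{XT}, $T(\alpha-\overline d^s\beta)=0$, so $\alpha-\overline d^s\beta=\xi\,\overline g$ with $\xi$ tempered.
\end{proof}

\begin{proof}[Proof of the corollaries]
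A compact oriented non-trapping surface with strictly convex boundary carries a smooth strictly convex function. This is due to Betel\'u, Gulliver and Littman \cite{BGL}; see \cite[Lemma~2.2]{PSUZ}. Corollary~\ref{static} follows. Corollary~\ref{fdp} is Theorem~\ref{transport} applied to $e^{i\tau t}u$.

For Corollary~\ref{xray}, let $\omega=0$ and let $U$ be as in Theorem~\ref{main}. If $p$ has rank $m$, Lemma~\ref{reg} and Theorem~\ref{transport} give $p(v,\dots,v)=Gu$, with $u$ of degree $m-1$ and zero over $U\cap\p M$. Since $G$ now reverses parity in $v$, we may replace $u$ by its part of parity $(-1)^{m-1}$. That part is $q(v,\dots,v)$ for a symmetric $(m-1)$-tensor $q$, and $p=d^sq$. This proves (b).

For (a), near the given point $x_0$ put $\rho_0=-y+Cy^2-C^{-1}\operatorname{dist}(\cdot,x_0)^2$, with the distance taken in an extension of $M$. If $C$ is large, then $G^2\rho_0>0$ near $x_0$, and $\rho_0<0$ in a punctured neighbourhood of $x_0$ in $M$. Extend $\rho_0$ to be negative on the rest of $M$, and take $\rho=\rho_0+c$ with $c>0$ small.
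\end{proof}

\section{Finite degree property on surfaces}\label{sec2}

In this section we prove Proposition~\ref{ucp} for $n=2$.

\subsection{Twistor space}

Choose an isothermal coordinate $z$ centred at $x_0$, so that $g=e^{2\lambda}|dz|^2$. Write unit vectors as $e^{-\lambda}(\mu\p_z+\bar\mu\p_{\bar z})$ with $\mu=e^{i\theta}$. A function has degree $m$ when its Fourier modes in $\theta$ lie in $[-m,m]$. The field $e^\lambda G-\mu\p_z-\bar\mu\p_{\bar z}$ is $\p_\theta$ times a real function of degree one. Therefore
\[
\mu e^\lambda X=Y+a\p_t,\qquad Y=\mu^2\p_z+\p_{\bar z}+bV,\qquad V=\p_\theta=i(\mu\p_\mu-\bar\mu\p_{\bar\mu}).
\]
Here $a$ and $b$ are quadratic polynomials in $\mu$ with coefficients smooth in $z$, and $\bar b=\bar\mu^2b$ when $|\mu|=1$.

Let $D=\{|z|<\delta\}$, with $\delta<1/2$ so small that $d\rho\neq0$, $G^2\rho>0$ and $G^2|z|^2>0$ over $\overline D$. Let $\DD=\{|\mu|<1\}$. The formula above defines $Y$ on $Z=\overline D\times\overline\DD$. Put
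\[
\kappa=1-|\mu|^2,\qquad\text{so that}\quad Y\kappa=\overline Y\kappa=0 .
\]
We have $[\p_{\bar\mu},Y]=-ib\,\p_{\bar\mu}$, and $Y,\overline Y,\p_\mu,\p_{\bar\mu}$ are independent where $\kappa>0$. By the Newlander--Nirenberg theorem, $D\times\DD$ is a complex surface with $T^{0,1}=\operatorname{span}(\p_{\bar\mu},Y)$.

For a real function $\Phi$ and $A=A_1\p_\mu+A_2\overline Y$, write the Levi form as
\[
\ell_\Phi(A)=\p\bar\p\Phi(A,\overline A)=\sum\ell_{jk}A_j\overline{A_k}.
\]
Taking $\eta=\bar\p\Phi$ in the next lemma gives $\ell_{11}$, $\ell_{12}$ and $\ell_{22}$, in this order. The proof is in Appendix~\ref{appA}.

\begin{lemma}\label{levi}
There are smooth functions $e_1,\dots,e_4$ on $Z$, independent of $\delta$, such that for every $(0,1)$-form $\eta$, with $\eta_1=\eta(\p_{\bar\mu})$ and $\eta_2=\eta(Y)$,
\begin{align*}
d\eta(\p_\mu,\p_{\bar\mu})&=\p_\mu\eta_1,\\
d\eta(\p_\mu,Y)&=\kappa\,\p_\mu(\eta_2/\kappa)+e_1\eta_2+\kappa e_2\eta_1,\\
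d\eta(\overline Y,Y)&=\overline Y\eta_2+e_3\eta_2+\kappa e_4\eta_1 .
\end{align*}
If $\eta_1\equiv0$, then also $|d\eta(\overline Y,\p_{\bar\mu})|\le C|\eta_2|/\kappa$.
\end{lemma}

We use two special cases repeatedly. If $\Phi\in C^\infty(Z)$ is harmonic in $\mu$ and $G\Phi=0$ on $|\mu|=1$, then $Y\Phi/\kappa$ is smooth on $Z$, and
\begin{equation}\label{L1}
\ell_{11}=0,\qquad \ell_{12}=O(\kappa),\qquad\ell_{22}=O(\kappa).
\end{equation}
If $\Phi=-k(z)\kappa$, then, with $C$ independent of $k$ and $\delta$,
\begin{equation}\label{L2}
\ell_{11}=k,\qquad |\ell_{12}|+|\ell_{22}+\kappa\,\overline YYk|\le C\kappa\,(|k|+|dk|).
\end{equation}

Apply \eqref{L2} to $\Psi=-k\kappa$ with $k=1-|z|^2/\delta$. Here $1/2\le k\le1$, $|dk|\le2$ and
\begin{equation}\label{zz}
\overline YY|z|^2=1+|\mu|^4+O(|z|).
\end{equation}
Thus $|\ell_{12}|\le C\kappa$ and $\ell_{22}\ge\kappa(\delta^{-1}-C)$. We now fix $\delta$ so small that \eqref{zz} has positive real part on $Z$ and
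\begin{equation}\label{Psi}
\ell_\Psi(A)\ge\tfrac14\big(|A_1|^2+\kappa|A_2|^2\big).
\end{equation}
The function $\Psi_0=-\log(-\Psi)$ then satisfies, for some $c>0$,
\begin{equation}\label{Psi0}
\ell_{\Psi_0}(A)=\frac{\ell_\Psi(A)}{k\kappa}+\Big|\frac{\bar\mu A_1}{\kappa}-\frac{\overline Yk}{k}A_2\Big|^2\ge c\,\|A\|^2,
\qquad \|A\|^2:=\frac{|A_1|^2}{\kappa^2}+|A_2|^2 .
\end{equation}

\begin{lemma}\label{stein}
For $\epsilon>0$ let $\Omega=D\cap\{\rho<\epsilon\}$. Then $\Omega\times\DD$ is Stein.
\end{lemma}

\begin{proof}
Let $q$ be either $q_1=\epsilon-\rho$ or $q_2=\delta^2-|z|^2$. As $q$ is real, $|Yq|\ge\kappa|\p_zq|$. We claim that $\operatorname{Re}\overline YYq\le C|Yq|$ on $Z$. For $q_2$ the left side is negative. For $q_1$, a zero of $Y\rho$ must have $\kappa=0$ and $G\rho=0$, and there $\overline YY\rho=e^{2\lambda}G^2\rho>0$. The claim follows by compactness.

Put $s=|Yq|/q$. By Lemma~\ref{levi}, the function $-\log q$ has $\ell_{11}=0$, $|\ell_{12}|\le Cs/\kappa$ and $\ell_{22}\ge s^2-Cs$. Completing the square in $s$ gives $\ell_{-\log q}(A)\ge-C'\|A\|^2$. By \eqref{Psi0}, $C''\Psi_0-\log q_1-\log q_2$ is a strictly plurisubharmonic exhaustion for large $C''$. Grauert's solution of the Levi problem gives the result.
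\end{proof}

\subsection{A separating plurisubharmonic function}

Let
\[
K=\{\rho\le0,\ \delta/4\le|z|\le\delta/2\}.
\]

\begin{lemma}\label{sep}
If $\epsilon$ is small, there are open sets $O,O_0\subset\Omega$ with $K\subset O$ and $x_0\in O_0\subset\{|z|<\delta/4\}$, and a bounded continuous plurisubharmonic function $\Phi$ on $\Omega\times\DD$, such that
\[
\Phi\le0\ \text{ on }O\times\DD,\qquad\Phi>0\ \text{ on }O_0\times\DD .
\]
\end{lemma}

\begin{proof}
We begin with a first integral. Given a unit vector over $\overline D$, follow its orbit in the direction in which $|z|$ decreases, until $G|z|^2=0$. Since $G^2|z|^2>0$, this defines a smooth map $\pi_0:S\overline D\to S\overline D$ that is constant along orbits.

Let $\pm v_0$ be the unit vectors in $\ker d\rho(x_0)$. On the orbits through $(x_0,\pm v_0)$ we have $\rho>0$ except at $x_0$. Hence the compact set $\pi_0(SN|_K)$ contains neither of the points $(x_0,\pm v_0)$. Composing $\pi_0$ with a bump function, we get a smooth $\psi\ge0$ with
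\[
G\psi=0,\qquad\psi(x_0,\pm v_0)=1,\qquad\psi=0\ \text{ over a neighbourhood }O'\text{ of }K .
\]
Extend $\psi$ to $Z$ harmonically in $\mu$. The extension is smooth and nonnegative, and it vanishes over $O'$. The Poisson kernel is at least $\kappa/4$, so $\psi\ge c_0\kappa$ over a neighbourhood of $x_0$, for some $c_0>0$.

By \eqref{L1} and \eqref{Psi} we can fix $\Lambda>0$ such that
\[
\Phi_1=2\psi+\Lambda\Psi
\]
is plurisubharmonic on $D\times\DD$. For $0<\nu\le1/2$, define over $\Omega$
\[
q=2\epsilon+|z|^2-\rho,\qquad k=\frac{c_0}3\Big(\frac q\epsilon\Big)^\nu,\qquad
\Phi_2=\psi-k\kappa,\qquad\Phi=\max(\Phi_1,\Phi_2).
\]
Note that $q>\epsilon+|z|^2$ and $k>c_0/3$ on $\Omega$. Both $\Phi_1$ and $\Phi_2$ are negative over $O=O'\cap\Omega$. Since $k(x_0)<c_0$, we have $\Phi_2>0$ over a neighbourhood $O_0$ of $x_0$. It remains to choose $\nu$ and $\epsilon$ so that $\Phi_2$ is strictly plurisubharmonic at each point of $\Sigma=\{\Phi_2\ge\Phi_1\}\subset\Omega\times\DD$. Indeed, off this closed set $\Phi=\Phi_1$.

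Since $\Psi\ge-\kappa$, on $\Sigma$ we have $\psi+k\kappa\le\Lambda\kappa$. Therefore
\begin{equation}\label{Sigma}
\psi\le\Lambda\kappa,\qquad k\le\Lambda,\qquad |z|^2<q\le(3\Lambda/c_0)^{1/\nu}\epsilon\qquad\text{on }\Sigma .
\end{equation}
The function $Yq$ does not depend on $\nu$ or $\epsilon$. Over $x_0$ it vanishes only at $\pm v_0$, where $\psi=1$ and $\kappa=0$. By compactness there is $c_1>0$, independent of $\nu$ and $\epsilon$, such that $|Yq|\ge c_1$ whenever $|z|\le c_1$ and $\psi\le\Lambda\kappa$.

Fix $\nu$ and let $\epsilon\to0$. By \eqref{Sigma}, eventually $|Yq|\ge c_1$ on $\Sigma$, and $\nu k/q\to\infty$ uniformly on $\Sigma$. Moreover
\[
dk=\frac{\nu k}{q}\,dq,\qquad-\overline YYk=\frac{\nu(1-\nu)k}{q^2}|Yq|^2-\frac{\nu k}q\,\overline YYq .
\]
So for $\epsilon$ small, depending on $\nu$, \eqref{L1} and \eqref{L2} show that the Levi matrix of $\Phi_2$ satisfies
\[
\ell_{11}=k,\qquad|\ell_{12}|\le C_1\kappa\,\frac{\nu k}q,\qquad\ell_{22}\ge\kappa\,\frac{c_1^2\nu k}{4q^2}\qquad\text{on }\Sigma,
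\]
with $C_1$ independent of $\nu$ and $\epsilon$. Its determinant is at least $\kappa\nu k^2q^{-2}(c_1^2/4-C_1^2\nu)$. We choose $\nu<c_1^2/(4C_1^2)$, and then $\epsilon$.
\end{proof}

\subsection{Runge approximation}

We use H\"ormander's estimate in the following form \cite[Cor.~5.3]{Dem}. Let $\mathcal Z$ be a Stein manifold of dimension $d$ with a K\"ahler form $\varpi$. Let $E$ be a holomorphic line bundle with a continuous Hermitian metric whose curvature current is at least $\varpi$. Then every $\bar\p$-closed $E$-valued $(d,1)$-form $\Gamma$ in $L^2$ equals $\bar\p W$ for an $E$-valued $(d,0)$-form $W$ with $\|W\|_{L^2}\le\|\Gamma\|_{L^2}$.

Fix $\epsilon$ as in Lemma~\ref{sep}. We treat the time frequency $\tau$ as a third complex variable. For $R>0$ let
\[
\mathcal Z=\Omega\times\DD\times\{\tau\in\C:|\tau|<R\},
\]
which is Stein by Lemma~\ref{stein}. Integrals over $\mathcal Z$ refer to Lebesgue measure in $(z,\mu,\tau)$.

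\begin{lemma}\label{runge}
Let $h$ and $p$ be polynomials in $(\mu,\tau)$ with coefficients in $C^\infty(\overline D)$ and $C_0^\infty(O_0)$, respectively. There are $B>0$ and $w_j\in C^\infty(\mathcal Z)$, holomorphic in $(\mu,\tau)$, such that
\[
(Y+h)w_j=p,\qquad\int_{\mathcal Z}|w_j|^2\kappa^B<\infty,\qquad\lim_{j\to\infty}\int_{\mathcal Z\cap\{z\in O\}}|w_j|^2\kappa^B=0 .
\]
\end{lemma}

\begin{proof}
Let $\eta$ be the $(0,1)$-part of $d\bar z$. Thus $\eta(Y)=1$, $\eta(\p_{\bar\mu})=\eta(\p_{\bar\tau})=0$ and $\bar\p\eta=0$. If a function is holomorphic in $(\mu,\tau)$, its $\bar\p$ is a multiple of $\eta$. The form
\[
\Theta=(dz-\mu^2d\bar z)\wedge(d\mu-i\mu b\,d\bar z)\wedge d\tau
\]
has type $(3,0)$ and satisfies $\bar\p\Theta=h_0\,\eta\wedge\Theta$ with $h_0=\p_\mu(i\mu b)$. Also, $|\Theta\wedge\overline\Theta|$ is a constant times $(1-|\mu|^4)$ times Lebesgue measure.

Let $E$ be the trivial line bundle with the operator $\bar\p_E=\bar\p+\mathcal A$, where $\mathcal A=(h-h_0)\eta$. It is holomorphic because $\bar\p\mathcal A=0$. The form $p\,\eta\wedge\Theta$ is $\bar\p_E$-closed, and the equation
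\begin{equation}\label{dbar}
\bar\p_E(w\Theta)=p\,\eta\wedge\Theta
\end{equation}
says exactly that $\p_{\bar\mu}w=\p_{\bar\tau}w=0$ and $(Y+h)w=p$. Its solutions are smooth by ellipticity.

For $A=A_1\p_\mu+A_2\overline Y+A_3\p_\tau$, add $|A_3|^2$ to the expression $\|A\|^2$ in \eqref{Psi0}. The K\"ahler form $\varpi=i\p\bar\p(\Psi_0+|\tau|^2)$ dominates a multiple of $\|A\|^2$, so $|\eta|_\varpi$ is bounded. The constant metric on $E$ has curvature $i(d\mathcal A-d\overline{\mathcal A})$. By Lemma~\ref{levi}, the only components of $d\mathcal A$ that can be nonzero are
\[
d\mathcal A(\p_\mu,Y),\ d\mathcal A(\overline Y,\p_{\bar\mu})=O(1/\kappa),\qquad d\mathcal A(\overline Y,Y),\ d\mathcal A(\p_\tau,Y)=O(1).
\]
Hence this curvature is at least $-(B_0-1)\varpi$ for some $B_0\ge1$. Since $\Phi$ is plurisubharmonic, the metric $\exp(-B_0(\Psi_0+|\tau|^2)-j\Phi)$ has curvature at least $\varpi$ for every $j\ge0$.

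Put $B=B_0+1$ and recall that $e^{-\Psi_0}$ is comparable to $\kappa$. The $L^2$ estimate gives solutions $w_j$ of \eqref{dbar} with
\[
\int_{\mathcal Z}|w_j|^2e^{-j\Phi}\kappa^B\le C\int_{\mathcal Z}|p|^2e^{-j\Phi}\kappa^B ,
\]
where $C$ is independent of $j$. The right side tends to zero by dominated convergence, because $\Phi>0$ over $O_0$. On the left side, $\Phi$ is bounded and $e^{-j\Phi}\ge1$ over $O$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ucp} for $n=2$]
On $|\mu|=1$ put $\tilde u=\mu^mu$ and $\tilde f=\mu^{m+1}e^\lambda f$. Then
\[
P\tilde u=\tilde f,\qquad P=Y+a\p_t-imb,
\]
and $\tilde f$ has only strictly positive Fourier modes. Let $\langle\cdot,\cdot\rangle$ be the bilinear pairing given by Lebesgue measure in $(t,z,\theta)$. The transpose of $P$ is $P'=-(Y+Vb+imb+a\p_t)$.

Fix $\vartheta\in C_0^\infty(\R)$, $p_0\in C_0^\infty(O_0)$ and an integer $l\ge0$. Apply Lemma~\ref{runge} with $\operatorname{supp}\vartheta\subset(-R,R)$, $p=p_0\mu^l$ and $h=Vb+imb+i\tau a$.

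We pass to boundary values as in \cite{BLP}. Write $w_j=\sum_{k\ge0}w_{jk}(z,\tau)\mu^k$. The integral $\int_\DD|\mu|^{2k}\kappa^B$ is comparable to $(1+k)^{-B-1}$. Hence $\sum_kw_{jk}e^{ik\theta}$ is a square integrable holomorphic function of $\tau$ with values in $L^2(\Omega;H^{-s}(S^1))$, where $s=(B+1)/2$. We keep the name $w_j$ for it. It still solves $(Y+h)w_j=p$, since this equation is a family of relations, each among finitely many of the $w_{jk}$. By the Cauchy estimates, $w_j$ and each of its $\tau$-derivatives tend to zero in $L^2(O;H^{-s}(S^1))$, uniformly on $\operatorname{supp}\vartheta$.

Set
\[
W_j=\int_\R e^{i\tau t}\vartheta(\tau)w_j\,d\tau,\qquad\check\vartheta(t)=\int_\R e^{i\tau t}\vartheta(\tau)\,d\tau .
\]
Then $W_j$ is a Schwartz function of $t$ with values in $L^2(\Omega;H^{-s}(S^1))$. It has only nonnegative Fourier modes, and $P'W_j=-\check\vartheta p$. Over $O$ it tends to zero in the Schwartz topology.

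Take $\chi\in C_0^\infty(\{|z|<\delta/2\})$ equal to one on $\{|z|\le\delta/4\}$. Since $u$ vanishes over $\{\rho>0\}$, the function $\chi\tilde u$ is supported over a compact subset of $\Omega$, and $(Y\chi)\tilde u$ is supported over $K$. Both are tempered, so
\[
-\langle\tilde u,\check\vartheta p\rangle=\langle\chi\tilde u,P'W_j\rangle=\langle\chi\tilde f,W_j\rangle+\langle(Y\chi)\tilde u,W_j\rangle .
\]
The first term on the right vanishes on integration in $\theta$. The second tends to zero. Thus $\langle\tilde u,\check\vartheta p_0\mu^l\rangle=0$. The functions $\check\vartheta$ are dense in the Schwartz space, so the Fourier mode of $u$ of order $-m-l$ vanishes on $\R\times O_0$ for every $l\ge0$. The same argument for $\bar u$ removes the modes of order $m+l$.
\end{proof}

\section{Finite degree property in higher dimensions}\label{sec3}

We now prove Proposition~\ref{ucp} for $n\ge3$.

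\subsection{Almost tangent rays}

Let $r$ be a positive multiple of $\epsilon\operatorname{dist}(\cdot,x_0)^2-\rho$. We choose $\epsilon>0$ and the multiple so that $|dr(x_0)|=1$ and $G^2r\le-2c_0<0$ near $x_0$. Choose coordinates $x=(r,x')$ that are centred and orthonormal at $x_0$. Near $x_0$ we then have
\begin{equation}\label{supp}
r\ge c|x|^2\quad\text{on the support of }u,
\end{equation}
with $c>0$. Write $v=(v_1,v')$ in an orthonormal frame whose first vector is $\nabla r/|\nabla r|$ and which equals the coordinate frame at $x_0$.

Let $\Q_k$ be the space of polynomials $Q(\lambda,\theta)$ on $\R\times\R^{n-1}$ of degree at most $k$ that are harmonic in $\theta$. Every polynomial of degree at most $k$ agrees on the cylinder $\R\times S^{n-2}$ with a unique element of $\Q_k$, and we identify the two. Similarly, for $\ve>0$, every function of degree $k$ on $S^{n-1}$ equals $Q(v_1/\ve,v')$ for a unique $Q\in\Q_k$. Fix $\chi\in C^\infty(\R)$, positive on $(-1,1)$ and zero elsewhere. Let $\Pi_k$ be the orthogonal projection onto $\Q_k$ in $L^2(\R\times S^{n-2},\chi(\lambda)\,d\lambda\,d\theta)$.

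For $(\lambda,\theta)$ on the cylinder with $|\lambda|\le2$, let $\gamma$ be the magnetic geodesic starting at $x$ with velocity
\[
v_\ve=\big(\ve\lambda,\sqrt{1-\ve^2\lambda^2}\,\theta\big),
\]
and let $\Delta(\varsigma)=\int_0^\varsigma(1-\omega(\dot\gamma))$ be the elapsed time. We use the rescaled coordinates $\tilde x=(r/\ve^2,x'/\ve)$, and write $W=(W_1,W')$ for the displacement from $x$ to $\gamma(\ve s)$ in them. Take a small $s_0>0$ and $\chi_1\in C_0^\infty(-s_0,s_0)$ equal to one on $[-s_0/2,s_0/2]$. For a $\Q_m$-valued function $F$ of $x$ and for $\tau\in\R$, define
\[
S_\pm F(x,\lambda,\theta)=\int_0^{\pm\infty}\chi_1(\ve s)\,e^{W_1+i\tau\Delta(\ve s)}\,F(\gamma(\ve s))\big(\dot\gamma_1(\ve s)/\ve,\dot\gamma'(\ve s)\big)\,ds
\]
and
\[
\mathcal NF=\big(\Pi_{m-1}S_+F,\ \Pi_k(S_+-S_-)F\big).
\]
The integer $k\ge m$ will be chosen in Lemma~\ref{ell}. The first component of $\mathcal N$ fixes the gauge, and the second contains the data.

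\begin{lemma}\label{symbol}
If $s_0$ is small, then for small $|x|$ and $\ve$ the operator $\mathcal N$ is the left quantization, in the variables $\tilde x$, of a symbol $\sigma(x,\ve,\tau;\zeta)$. This symbol is a smooth function of $(x,\ve,\tau)$, up to $\ve=0$, with values in $S^{-1}(\R^n_\zeta)$. At $\ve=0$ it does not depend on $\tau$.
\end{lemma}

\begin{proof}
Taylor's formula gives
\begin{equation}\label{taylor}
W_1=|dr(x)|\lambda s-as^2,\qquad W'=sb,\qquad\dot\gamma_1(\ve s)/\ve=\lambda-2a's .
\end{equation}
Here $a\ge c_0$, $a'$ and $b$ are smooth functions of $(x,\ve\lambda,\ve s,\theta)$. When the first three arguments vanish, $b=\theta$ and
\[
a=a'=a_0(\theta):=-\tfrac12G^2r(x_0,(0,\theta)).
\]
Note that $a_0$ is a polynomial of degree at most two.

We treat $S_+$; the case of $S_-$ is the same. Write $W'=R\hat\theta$ with $|\hat\theta|=1$, and $W_1=RL$. We change variables from $(s,\lambda,\theta)$ to $(R,L,\hat\theta)$ in two steps. Put $\varsigma=\ve s$. For small $x$ and $\ve\lambda$, the map $(\varsigma,\theta)\mapsto(\varsigma|b|,b/|b|)$ is a diffeomorphism near $\{0\}\times S^{n-2}$. Thus $s=RJ$, where $J$ and $\theta$ are smooth functions of $(x,\ve\lambda,\ve R,\hat\theta)$ and $J$ is close to one. Next, $L=|dr|J\lambda-RJ^2a$. At fixed $(R,\hat\theta)$ with $\ve R\le2s_0$,
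\[
\p_\lambda L=|dr|J+O(\ve)+O(\ve R)\ge1/2 .
\]
So the change of variables is invertible, and the derivatives of its inverse, also in the parameters, grow at most polynomially in $R$.

We have $dW=R^{n-1}dR\,dL\,d\hat\theta$ and $e^{W_1}\le Ce^{-c_0s^2/2}$. Hence the matrix entries of $\Pi_jS_+$ act by integrating $F(\tilde x+W)$ against kernels
\[
\mathsf k(W)=R^{1-n}\,\mathsf K(x,\ve,\tau;R,L,\hat\theta).
\]
Here $\mathsf K$ is smooth for $R\ge0$ and supported in $|L|\le C(1+R)$. All its derivatives are $O(e^{-cR^2})$, locally uniformly in $\tau$. Therefore $\mathsf k$ and its derivatives in $(x,\ve,\tau)$ satisfy
\[
|\p_W^\beta\mathsf k|\le C_{\beta,l}|W|^{1-n-|\beta|}(1+|W|)^{-l}\qquad\text{for all }\beta,l .
\]
A dyadic decomposition writes $\int e^{i\zeta\cdot W}\mathsf k\,dW$ as $\sum_{j\ge0}2^{-j}\mathsf s_j(2^{-j}\zeta)$, with $\mathsf s_j$ bounded in the Schwartz space. Such a sum lies in $S^{-1}$. The last assertion holds because $\Delta(0)=0$.
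\end{proof}

Let $\sigma_0(\zeta)$ be the symbol at $x=0$, $\ve=0$.

\begin{lemma}\label{ell}
For $k$ large there is $c>0$ such that $|\sigma_0(\zeta)F|\ge c\,(1+|\zeta|)^{-1}|F|$ for all $\zeta\in\R^n$ and $F\in\Q_m$.
\end{lemma}

\begin{proof}
By \eqref{taylor}, $\sigma_0=(\Pi_{m-1}\sigma_+,\Pi_k(\sigma_+-\sigma_-))$, where
\[
\sigma_\pm(\zeta)F=\int_0^{\pm\infty}e^{(1+i\zeta_1)(\lambda s-a_0s^2)+is\zeta'\cdot\theta}F(\lambda-2a_0s,\theta)\,ds .
\]
The norm $|\sigma_0(\zeta)F|$ is nondecreasing in $k$.

\emph{Large frequencies.} Take $k=m$. For $\zeta\ne0$, the function $l_\zeta=\zeta_1\lambda+\zeta'\cdot\theta$ on the cylinder has zero as a regular value. Substituting $s/\Lambda$ for $s$ shows that, as $\Lambda\to\infty$,
\[
\Lambda\sigma_0(\Lambda\zeta)F\to\sigma_\infty(\zeta)F=\Big(\Pi_{m-1}\frac{iF}{l_\zeta+i0},\ 2\pi\,\Pi_m\big(\delta(l_\zeta)F\big)\Big)
\]
as distributions in $\zeta\neq0$. By the symbol estimates the family is equicontinuous, so the convergence is uniform on $|\zeta|=1$.

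Suppose that $\sigma_\infty(\zeta)F=0$. Pairing the second component with $F$ shows that $F=0$ on $\{l_\zeta=0,\ |\lambda|<1\}$. We claim that $F=l_\zeta Q$ with $Q\in\Q_{m-1}$. If $\zeta_1\ne0$, division in $\lambda$ gives $F=l_\zeta Q+F_0(\theta)$. The polynomial $F_0$ vanishes on the set $\{|\zeta'\cdot\theta|<|\zeta_1|\}$. As $n\ge3$, this is a nonempty open subset of the connected sphere $S^{n-2}$, so $F_0=0$. If $\zeta_1=0$, apply Lemma~\ref{div} on $S^{n-2}$ to the coefficient of each power of $\lambda$. This proves the claim.

The first component of $\sigma_\infty(\zeta)F$ is now $iQ$, so $F=0$. Thus $\sigma_\infty$ is injective, and the estimate holds for $|\zeta|\ge R_0$, with $R_0$ independent of $k\ge m$.

\emph{Bounded frequencies.} Fix $\zeta$ and suppose that $\sigma_0(\zeta)F=0$ for all $k$. Polynomials are dense, so $(\sigma_+-\sigma_-)F=0$ for $|\lambda|<1$. The operator
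\[
\mathsf D=(1+i\zeta_1)\lambda+i\zeta'\cdot\theta-2a_0(\theta)\p_\lambda
\]
maps $\Q_{m-1}$ to $\Q_m$. It raises the degree in $\lambda$ by one and multiplies the leading coefficient by $1+i\zeta_1\neq0$. Descending induction on that degree gives $F=\mathsf DQ+F_0(\theta)$ with $Q\in\Q_{m-1}$.

The integrand of $\sigma_\pm\mathsf DQ$ is an $s$-derivative, and $\sigma_\pm\mathsf DQ=-Q$. So $(\sigma_+-\sigma_-)F$ is $F_0$ times a Gaussian integral over $\R$, which is nonzero. Hence $F_0=0$. The first component of $\sigma_0(\zeta)F$ is then $-Q$, so $F=0$.

Thus the open sets $\{(\zeta,F):\sigma_0(\zeta)F\ne0\}$, which increase with $k$, cover the compact set $\{|\zeta|\le R_0,\ |F|=1\}$. One of them contains it.
\end{proof}

\subsection{The weighted estimate}

Fix $k$ as in Lemma~\ref{ell}. Let $\chi_\delta\in C_0^\infty(\{|x|<2\delta\})$ take values in $[0,1]$ and equal one on $\{|x|\le\delta\}$. For an integer $j\ge0$ let $\mathcal H=H^{-j}(\R_\tau)$.

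\begin{lemma}\label{est}
For every sufficiently small $\delta$ the following holds. Given $j$ and $R$, if $\ve$ is small enough, then
\[
\|F\|_{L^2(\R^n_{\tilde x};\mathcal H)}\le C\|\chi_\delta\mathcal NF\|_{H^1(\R^n_{\tilde x};\mathcal H)}
\]
for all $F\in L^2(\R^n;\mathcal H\otimes\Q_m)$ supported in $\{|x|\le\delta,\ |\tau|\le R\}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{ell} and Plancherel's theorem, $\|F\|_{L^2}\le C\|\operatorname{Op}(\sigma_0)F\|_{H^1}$, with $C$ independent of $\mathcal H$. Let $\sigma_1=\sigma|_{\ve=0}$. Since $\chi_\delta F=F$,
\[
\operatorname{Op}(\sigma_0)F=\chi_\delta\mathcal NF-\operatorname{Op}(\chi_\delta(\sigma_1-\sigma_0))F+[\operatorname{Op}(\sigma_0),\chi_\delta]F-\operatorname{Op}(\chi_\delta(\sigma-\sigma_1))F .
\]
The $L^2\to H^1$ norm of an operator of order $-1$ is bounded by finitely many seminorms of its symbol, and each $\tilde x$-derivative of a smooth function of $x$ gains a factor $\ve$. The second and third operators on the right are independent of $\tau$, and their norms are at most $C\delta+C_\delta\ve$.

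The last operator and each of its $\tau$-derivatives have norm $O(\ve)$ for $|\tau|\le R+1$. After multiplication by a cutoff in $\tau$, it therefore has norm $O(\ve)$ on $H^j(\R_\tau)$-valued functions, by the Leibniz rule. The same holds for its adjoint, so by duality it has norm $O(\ve)$ on $\mathcal H$-valued functions. We absorb the three terms by choosing first $\delta$ and then $\ve$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ucp} for $n\ge3$]
Fix $\delta$ as in Lemma~\ref{est}, so small that magnetic geodesics starting in $\{|x|\le2\delta\}$ lie outside $\{|x|\le\delta\}$ at parameters $s_0/2\le|\varsigma|\le s_0$. Let $\hat u$ be the Fourier transform in $t$, let $\vartheta\in C_0^\infty(\R_\tau)$, and put
\[
w_0=\chi_{\delta/2}\vartheta\hat u,\qquad h=(G\chi_{\delta/2})\vartheta\hat u,\qquad G_\tau=G+i\tau(1-\omega).
\]
As $u$ is tempered, $w_0$ and $h$ are $C^2$ functions on $SN$ with values in $\mathcal H$, for some $j$. We have $G_\tau w_0=\chi_{\delta/2}\vartheta\hat f+h$. By \eqref{supp}, $h$ is supported in $\{r\ge3\delta_1\}$ for some $\delta_1>0$ independent of $\vartheta$.

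We now fix the gauge. The map $Q\mapsto\Pi_{m-1}[Q(\lambda,\sqrt{1-\ve^2\lambda^2}\,\theta)]$ on $\Q_{m-1}$ tends to the identity as $\ve\to0$. So for small $\ve$ we can subtract from $w_0$, fibre by fibre, a function of degree $m-1$ such that the difference $w_\ve$ satisfies
\begin{equation}\label{gauge}
\Pi_{m-1}[w_\ve(x,v_\ve)]=0 .
\end{equation}
The function $w_\ve$ is again $C^2$ and supported where $|x|\le\delta$ and $\tau\in\operatorname{supp}\vartheta$. It solves $G_\tau w_\ve=f_\ve+h$ with $f_\ve$ of degree $m$. For $|x|\le2\delta$, any $v$ and either sign, integration along the orbit gives
\begin{equation}\label{rep}
w_\ve(x,v)=-\int_0^{\pm\infty}\chi_1(\varsigma)\,e^{i\tau\Delta(\varsigma)}(f_\ve+h)(\varphi_\varsigma(x,v))\,d\varsigma .
\end{equation}

Define $F$ by $f_\ve(x,v)=e^{r/\ve^2}F(x)(v_1/\ve,v')$. At $v=v_\ve$, \eqref{rep} reads
\[
-e^{-r/\ve^2}w_\ve=\ve S_\pm F+E_\pm,
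\]
where $E_\pm$ is $e^{-r(x)/\ve^2}$ times the integral of the term containing $h$. By \eqref{gauge},
\[
\ve\,\mathcal NF=-\big(\Pi_{m-1}E_+,\ \Pi_k(E_+-E_-)\big).
\]
For $|\lambda|\le1$, \eqref{taylor} shows that $r\le r(x)+C\ve^2$ along $\gamma$. Hence, for small $\ve$, $E_\pm$ vanishes unless $r(x)\ge2\delta_1$. Lemma~\ref{est} gives $\|F\|\le C\ve^{-C}e^{-2\delta_1/\ve^2}$. It follows that $f_\ve\to0$ in the $\mathcal H$-valued $L^2$ space over $\{r<\delta_1\}$.

If $r(x)<\delta_1$, use \eqref{rep} with the sign for which $\pm Gr(x,v)\le0$. By concavity of $r$, that part of the orbit stays in $\{r<\delta_1\}$, where $h=0$. The magnetic flow preserves volume, so $w_\ve\to0$ in $L^2$ over $\{r<\delta_1\}$ as well. But the spherical harmonics of $w_\ve$ of order at least $m$ are those of $w_0$ and do not depend on $\ve$. They therefore vanish there. Since $\vartheta$ was arbitrary, $u$ has degree $m-1$ over $\{r<\delta_1,\ |x|<\delta/2\}$.
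\end{proof}

\appendix

\section{The Levi form}\label{appA}

\begin{proof}[Proof of Lemma~\ref{levi}]
Since $\bar b-\bar\mu^2b$ vanishes on $|\mu|=1$, it equals $(1-|\mu|^4)e$ with $e$ smooth. Applying $\p_\mu$ to this identity shows that $\p_\mu b-2\mu e$ vanishes on $|\mu|=1$, so it is a smooth multiple of $\kappa$. With $H=\p_z+eV$ we have
\[
\overline Y=\bar\mu^2Y+(1-|\mu|^4)H .
\]
A $(0,1)$-form $\eta$ annihilates $\overline Y$ and $\p_\mu$. Hence
\[
\eta(H)=-\frac{\bar\mu^2\eta_2}{1-|\mu|^4},\qquad\eta(V)=-i\bar\mu\,\eta_1 .
\]
For $A$ of type $(1,0)$ and any vector field $A'$ we have $d\eta(A,A')=A(\eta(A'))-\eta([A,A'])$. This gives the first formula at once. Next,
\[
[\p_\mu,Y]=2\mu H+(\p_\mu b-2\mu e)V+ib\,\p_\mu ,
\]
so that
\[
d\eta(\p_\mu,Y)=\p_\mu\eta_2+\Big(\frac1\kappa-\frac1{1+|\mu|^2}\Big)\bar\mu\,\eta_2+i\bar\mu(\p_\mu b-2\mu e)\eta_1 .
\]
This is the second formula, because $\kappa\,\p_\mu(\eta_2/\kappa)=\p_\mu\eta_2+\bar\mu\eta_2/\kappa$. For the third, note that
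\[
[\overline Y,Y]=-(Y\bar\mu^2)Y+(1-|\mu|^4)[H,Y],
\]
and that $[H,Y]=(H\mu^2)\p_z+(Hb-Ye)V$ is a smooth combination of $H$ and $V$. Finally, $Y,H,\p_\mu,\p_{\bar\mu}$ is a smooth frame on $Z$. If $\eta_1\equiv0$, then $\eta$ is therefore $O(|\eta_2|/\kappa)$ on any smooth vector field, in particular on $[\overline Y,\p_{\bar\mu}]$.
\end{proof}

\section{Regularity for the transport equation}\label{appB}

The argument at glancing points follows \cite[Thm.~5.1.1]{PSU23} and \cite[App.~B]{OPS}. We repeat it because we have only local data and do not assume simplicity.

\begin{proof}[Proof of Lemma~\ref{reg}]
Let $\mathcal O_+$ and $\mathcal O_-$ be the sets of $(x,v)\in SU$ whose forward, respectively backward, orbit stays in $U$ until it leaves $M$. Denote the exit parameters by $s_-\le0\le s_+$. If $\pm G\rho(x,v)\ge0$, the corresponding half-orbit stays in the compact set $\{\rho\ge\rho(x)\}$. There $G^2\rho$ has a positive lower bound, so the half-orbit leaves $M$. Thus $SU=\mathcal O_+\cup\mathcal O_-$.

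Put
\[
I(s)=\int_0^sf(\phi_\varsigma(t,x,v))\,d\varsigma,\qquad u=-I(s_\pm)\quad\text{on }\R\times\mathcal O_\pm .
\]
By hypothesis the two definitions agree on the overlap. The function $u$ satisfies $Xu=f$ along orbits and vanishes over $U\cap\p M$. It is independent of $t$ if $f$ is.

By strict convexity, an orbit in $U$ that is not a single point meets $\p M$ transversally. So away from $S(\p M)$ the sets $\mathcal O_\pm$ are open, the functions $s_\pm$ are smooth, and $u$ is smooth and tempered.

Near a point of $S(\p M)$, extend $g$, $\omega$, $y$ and $f$ across the boundary, keeping $f$ tempered. At that point, $s\mapsto y(\varphi_s(x,v))$ has a nondegenerate double zero at $s=0$. The Malgrange preparation theorem gives $s_\pm=a\pm\sqrt b$ nearby, with $a,b$ smooth in $(x,v)$ and $b\ge0$ on $SM$. Therefore
\[
u=-E(\sqrt b),\qquad E(s)=\tfrac12\big(I(a+s)+I(a-s)\big).
\]
The function $E$ is smooth and even in $s$, and so is $E'(s)/s=\int_0^1E''(\varsigma s)\,d\varsigma$. Iterating, we see that $E(\sqrt b)$ is smooth in $b\ge0$ and in the parameters, and that each of its derivatives is bounded by finitely many derivatives of $E$. Hence $u$ is smooth and tempered here too.
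\end{proof}

\end{document}
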